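# Uniform sparse recovery from $O(s\log N)$ random Fourier samples

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $O(s\log N)$ random rows of the $N\times N$ discrete Fourier matrix suffice for $\ell_1$ minimization to recover all $s$-sparse vectors simultaneously, stably and robustly. This is the optimal order, conjectured in 2006. The corresponding statement is false for the Walsh–Hadamard matrix. The proof rests on a new metric entropy bound for functions concentrated in both time and frequency.

## 1. Introduction

Candès, Romberg and Tao [6] showed that a *fixed* $s$-sparse vector in $\mathbb C^N$ is recovered by $\ell_1$ minimization from $O(s\log N)$ random Fourier coefficients. Candès and Romberg [5] extended this, with random signs, to incoherent bases. They asked whether one can reduce the extra logarithms needed when a single sample must recover *all* sparse vectors. Rudelson and Vershynin [14] called the number of Fourier samples required for this the "central remaining problem", and recorded the conjecture that it is $O(s\log N)$. The previous upper bounds are as follows.

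| Source | Order of the number of samples |
|---|---|
| Candès–Tao [7] | $s\log^6N$ |
| Rudelson–Vershynin [14] | $s\log^2 s\,\log(s\log N)\log N$ |
| Cheraghchi–Guruswami–Velingker [8] | $s\log^3s\,\log N$ |
| Bourgain [2] | $s\log s\,\log^2N$ |
| Haviv–Regev [13] | $s\log^2s\,\log N$ |
| Burstein–Iosevich–Krause [4] | $s\log(2s)\log(2eN/s)$ |

All these bounds also hold for the Walsh–Hadamard matrix. For that matrix the last one is optimal once $\min(s,N/s)\ge\log^CN$, by Błasiok, Lopatto, Luh, Marcinek and Rao [1]. Further progress must therefore use the arithmetic of $\mathbb Z_N$. We prove the conjecture, which saves a factor $\log N$ over [4] when $s=N^\theta$ with $0<\theta<1$.

### Results

Let $G$ be an abelian group of order $N\ge3$, identified with its dual through a symmetric nondegenerate bicharacter $\chi$. For $\mathbb Z_N$ we take $\chi(t,\xi)=e^{2\pi it\xi/N}$. Norms use counting measure, and
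$$\hat f(\xi)=N^{-1/2}\sum_tf(t)\overline{\chi(t,\xi)}.$$
The letters $C,c$ denote positive absolute constants that may change from line to line.

**Theorem A.** Let $\Omega$ be a uniformly random $m$-element subset of $\mathbb Z_N$, let $\mathsf F_\Omega x=\sqrt{N/m}\,\hat x|_\Omega$, and let $1\le s\le N$.

(a) If $m\ge Cs\log N$, the following holds with probability at least $1-e^{-cm/s}$. For all $x,y,\nu$ with $\|y-\mathsf F_\Omega x\|_2\le\nu$, every minimizer $x^\sharp$ of $\|z\|_1$ subject to $\|y-\mathsf F_\Omega z\|_2\le\nu$ satisfies
$$\|x^\sharp-x\|_2\le8\nu+\frac{\|x-x_s\|_1}{\sqrt s}.$$
Here $x_s$ keeps the $s$ largest entries of $x$. In particular, all $s$-sparse vectors are recovered exactly from noiseless data.

(b) If $s\ge2$ and $m\le\min(cs\log N,N/2)$, the probability that noiseless $\ell_1$ minimization recovers all $s$-sparse vectors tends to $0$ as $N\to\infty$.

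Part (a) comes from a theorem for all finite abelian groups. Put
$$\Lambda=\log N+\log\#\{\text{subgroups of }G\}.$$
If $G$ has $r$ generators, so does every subgroup, and $\Lambda\le(r+1)\log N$. Thus $\Lambda\le C\log N$ for the one-, two- and three-dimensional discrete Fourier transforms.

**Theorem B.** Let $0<\varepsilon\le1/2$, $s\ge1$ and $\varepsilon^{-C}s\Lambda\le m\le N$. Let $\Omega\subset G$ be a uniformly random $m$-element set, or contain each point independently with probability $m/N$. With probability at least $1-\exp(-\varepsilon^Cm/s)$,
$$\frac Nm\sum_{t\in\Omega}|f(t)|^2\ge(1-\varepsilon)\|f\|_2^2\qquad\text{whenever }\|\hat f\|_1\le\sqrt s\,\|f\|_2 .$$

This is the lower restricted isometry inequality on the whole cone of approximately sparse vectors, which is what recovery requires. We do not prove the upper inequality at this sample size.

**Corollary C.** Let $C\log N\le m\le N$, and obtain $I$ by deleting $m$ random elements from $\{1,\dots,N\}$. With probability at least $1-1/N$, every trigonometric polynomial $F$ with spectrum in $I$ satisfies
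$$\|F\|_{L^2(\mathbb T)}\le C\sqrt{(N/m)\log N}\,\|F\|_{L^1(\mathbb T)}.$$

For $m$ proportional to $N$, the work of Bourgain and Talagrand (see [16]), extended in [12, 18], gives the factor $\sqrt{\log N\log\log N}$ for bounded orthonormal systems. Corollary C removes the iterated logarithm for the trigonometric system.

The main new ingredient is the next theorem. Define
$$Y_a=\{h:\|h\|_\infty\le a^{-1/2},\ \|h\|_1\le a^{1/2}\},\qquad\|x\|_{(b)}=\max_{|S|\le b}\|x1_S\|_2 .$$

**Theorem D.** There is an absolute constant $C_0$ such that, for $a,b\ge1$ and $0<\delta\le1/2$, the set $Y_a$ contains a $\delta$-net for the norm $h\mapsto\|\hat h\|_{(b)}$ of cardinality at most
$$\exp\Big(\delta^{-C_0}\,\frac{ab}N\,\Lambda\Big).$$

### Outline

Put $K=ab/N$. Maurey's empirical method describes a function concentrated on $a$ times and $b$ frequencies by about $K\log N$ samples, each costing $\log N$ bits. We use only $O(K)$ such samples on each side. They locate the two supports with a constant proportion of false positives. Section 3 shows that the false positives in time and in frequency are almost orthogonal, unless a support has large additive energy. In that case, Section 2 places the support in a small, cheaply described set, where we can afford more samples. Section 4 deduces Theorem D, and Sections 5–7 deduce the other results.

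The contrast between $\mathbb Z_N$ and $\mathbb F_2^n$ parallels Green's work on random Cayley graphs [11], and Section 2 is in the spirit of the counting arguments of [11, 9]. The operators in Section 3 are modelled on the creation and annihilation operators of [3]. Section 6 uses the entropic descent of [4].

## 2. Containers for additive energy

Let $\operatorname{En}(B)$ be the number of solutions of $x_1+x_2=x_3+x_4$ in $B$. We use three known theorems, in which $J\ge1$.

* **Balog–Szemerédi–Gowers** [17]. If $\operatorname{En}(B)\ge|B|^3/J$, some $B'\subset B$ has $|B'|\ge(2J)^{-C}|B|$ and $|B'+B'|\le(2J)^C|B'|$.
* **Plünnecke–Ruzsa** [17]. If $|B+B|\le J|B|$, then $|kB-lB|\le J^{k+l}|B|$.
* **Sanders** [15, Theorem 1.1]. If $|B+B|\le J|B|$, then $2B-2B$ contains a coset progression $M=H+\{\sum_{i\le r}l_ix_i:|l_i|\le L_i\}$, where $H$ is a subgroup, $r\le C\log^6(2J)$ and $|M|\ge\exp(-C\log^7(2J))|B|$.

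**Lemma 1.** Let $b\ge1$, $\kappa\ge2$ and $L(\kappa)=\exp(C\log^8(2\kappa))$. There is a family of at most $e^{C\kappa\Lambda}$ subsets of $G$, each of size at most $L(\kappa)b$, with the following property. For every $S$ with $|S|\le b$, some member $S'$ satisfies $\operatorname{En}(S\setminus S')\le b^3/\kappa$.

*Proof.* A *symbol* is a group element, a subgroup, an integer in $[0,N]$, or a separator. There are at most $e^{C\Lambda}$ symbols.

*Claim.* Suppose $|B|=n$, $\operatorname{En}(B)=n^3/J$, and
$$\operatorname{En}(T)\le(|T|/n)^2\operatorname{En}(B)\quad\text{for all }T\subset B.\tag{1}$$
Then some set of size at most $n\exp(C\log^8(2J))$, described by $CJ$ symbols, contains at least $n/50$ points of $B$.

The three theorems give $B'\subset B$ and a coset progression $M\subset2B'-2B'$ with $|B'+M|\le(2J)^C|B'|$. Averaging over $x\in B'+M$ gives a set $W=x-M$ with
$$|W|\le(2J)^Cn,\qquad|W\cap B|\ge n\exp(-C\log^7(2J)).$$
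It is described by $C\log^6(2J)$ symbols.

We now enlarge $W$ repeatedly. Suppose $B_1=W\cap B$ has $\sigma n$ elements, where $\sigma\le1/50$. Put $k=\lceil480(\sigma J+\sqrt J)\rceil$. Choose $x_1,\dots,x_k,y_1,\dots,y_k$ independently and uniformly in $B$, and set
$$W'=\bigcup_{i,j}(W+x_i-y_j)\cup(x_i+y_j-W).$$
We show that $\mathbb E|W'\cap B|\ge2\sigma n$.

For $z\in B$, let $\Gamma_z$ be the set of $(x,y)\in B^2$ with $z\in(B_1+x-y)\cup(x+y-B_1)$, and put $\rho(z)=|\Gamma_z|/n^2$. The bipartite graph $\Gamma_z$ has maximum degree at most $2\sigma n$. So the number of pairs $(x_i,y_j)\in\Gamma_z$ has mean $k^2\rho$ and second moment at most $k^4\rho^2+4k^3\sigma\rho+k^2\rho$. By Cauchy–Schwarz,
$$\mathbb P(z\in W')\ge\frac{\rho(z)}{\rho(z)+\theta},\qquad\theta=\frac1{96J}.$$

Let $T=\{z:\rho(z)\ge\theta\}$. If $|T|\ge4\sigma n$, the desired bound follows. Otherwise, by (1), at most $25\sigma^2\operatorname{En}(B)\le\sigma\operatorname{En}(B)/2$ additive quadruples lie in $T\cup B_1$. By (1) for $B\setminus B_1$, at least $\sigma\operatorname{En}(B)$ quadruples meet $B_1$. Hence at least $\sigma\operatorname{En}(B)/2$ have one entry in $B_1$ and another outside $T\cup B_1$. There are 12 choices for the positions of these entries, so
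$$12n^2\sum_{z\notin T}\rho(z)\ge\frac{\sigma n^3}{2J}.$$
Thus $\mathbb E|W'\cap B|\ge\sum_{z\notin T}\rho(z)/(2\theta)\ge2\sigma n$ in this case too.

Fix a choice that at least doubles $\sigma$, and repeat until $\sigma>1/50$. There are at most $C\log^7(2J)$ steps, and each multiplies $|W|$ by at most $2k^2\le CJ^2$. The values of $\sigma$ sum to at most 1, so the steps use at most $C(J+\sqrt J\log^7(2J))\le CJ$ symbols. This proves the claim.

Now start with $S'=\emptyset$. While $\operatorname{En}(S\setminus S')>b^3/\kappa$, choose a nonempty $B\subset S\setminus S'$ maximizing $\operatorname{En}(B)/|B|^2$. It satisfies (1), and $J\le\kappa n/b\le\kappa$. Add the set given by the claim to $S'$. Each round covers at least $n/50$ new points of $S$, so $\sum n\le50b$ and $\sum J\le50\kappa$. The final $S'$ has the required size and is described by $C\kappa$ symbols. ∎

## 3. An uncertainty principle for sampling errors

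Call a vector $w$ **$a$-flat** if it has at most $a$ nonzero entries and $\|w\|_\infty\le a^{-1/2}$. A **sample** of such a $w$ is a random pair $(\omega,t)$ with
$$\mathbb P(\pm1,t)=\frac{(\operatorname{Re}w(t))_\pm}{2\sqrt a},\qquad\mathbb P(\pm i,t)=\frac{(\operatorname{Im}w(t))_\pm}{2\sqrt a}.$$
The remaining probability goes to the null sample $(0,0)$. Thus $\mathbb E[2\sqrt a\,\omega1_{\{t\}}]=w$. Each point occurs in a non-null sample with probability at most $1/a$.

Let $u$ be $a$-flat with support $A$, let $\hat v$ be $b$-flat with support $S$, and put $K=ab/N$. Take independent samples $(\omega_j,\xi_j)_{j\le k}$ of $\hat v$ and $(\omega'_i,t_i)_{i\le k'}$ of $u$. The functions $g=\sqrt a\operatorname{Re}v$ and $y=\sqrt b\operatorname{Re}\hat u$ have the unbiased estimates
$$\tilde g=\frac{2\sqrt K}k\sum_j\operatorname{Re}\big(\omega_j\chi(\cdot,\xi_j)\big),\qquad\tilde y=\frac{2\sqrt K}{k'}\sum_i\operatorname{Re}\big(\omega_i'\overline{\chi(t_i,\cdot)}\big).$$

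For $0<\eta\le1/2$ put
$$\psi(x)=1-\frac12\int_{-1}^1e^{i\theta x/\eta}\,d\theta\qquad(x\in\mathbb R).$$
Then $0\le\psi\le2$, $\psi(0)=0$, $\psi$ is $\eta^{-1}$-Lipschitz, and $|1-\psi(x)|\le\eta/|x|$. Let $P_0,P$ be multiplication by $\psi(g),\psi(\tilde g)$. Let $Q_0,Q$ be the Fourier multipliers $\psi(y),\psi(\tilde y)$. Set
$$\Delta=PQ-P_0Q_0 .$$

**Proposition 2.** There are absolute constants $C_1,C_2$ with the following property. Let $q\ge1$ be an integer, $r=\lceil C_1q/\eta\rceil$ and $d=4qr$. Assume:

1. $k,k'\ge\max(d^2,\eta^{-C_2}K)$.
2. Either $k\ge\eta^{-C_2}Kd$, or both $\operatorname{En}(S)\le(\eta/d)^{C_2}b^3$ and $K\ge(d/\eta)^{C_2}$.
3. Condition 2 also holds with $(k',A,a)$ in place of $(k,S,b)$.

Then every fixed unit vector $\varphi\in\mathbb C^G$ satisfies
$$\mathbb E\|\Delta\varphi\|_2^2\le\eta^2,\qquad\mathbb E\|(\Delta^*\Delta)^q\varphi\|_2^2\le(\eta/2)^{4q}.$$

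*Proof.* We work in the Hilbert space $\mathcal H$ of $\mathbb C^G$-valued functions of the samples, with $\|\Phi\|^2=\mathbb E\|\Phi\|_2^2$.

Let $\mathbb E_j$ average over $(\omega_j,\xi_j)$, and put $\partial_j=1-\mathbb E_j$. Define $\mathbb E'_i,\partial'_i$ likewise for the samples of $u$. These are commuting orthogonal projections. Call the eigenvalues of $\sum\partial_j+\sum\partial'_i$ *degrees*. Let $\mathcal H_n$ be the subspace of degree at most $n$, and let $\Pi$ project onto $\mathcal H_d$. For $\Phi\in\mathcal H_d$,
$$\sum_j\|\partial_j\Phi\|^2\le d\|\Phi\|^2,\qquad\sum_{i,j}\|\partial_i\partial_j\Phi\|^2\le d^2\|\Phi\|^2,\tag{2}$$
and similarly for $\partial'$.

Let $U_j$ be multiplication by $\operatorname{Re}(\omega_j\chi(\cdot,\xi_j))$, and let $V_i$ be the Fourier multiplier $\operatorname{Re}(\omega'_i\overline{\chi(t_i,\cdot)})$. Define
$$X=k^{-1/2}\sum_j(U_j-\mathbb EU_j),\qquad\alpha=k^{-1/2}\sum_j\mathbb E_jU_j\partial_j,\qquad\beta=k'^{-1/2}\sum_i\mathbb E'_iV_i\partial'_i .$$
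Here $\mathbb EU_j$ is the deterministic mean of $U_j$, while $\mathbb E_jU_j\partial_j$ is a composition of operators. Both $\alpha$ and $\beta$ lower the degree by exactly one.

Put $P_1=P-P_0$, $Q_1=Q-Q_0$ and $\rho=2\eta^{-1}\sqrt{K/k}$. Since $\tilde g=g+\eta\rho X$, we have the pointwise bound
$$|P_1|\le\min(2,\rho|X|).\tag{3}$$
Every estimate below has a mirror image with time and frequency exchanged, in which $\rho'=2\eta^{-1}\sqrt{K/k'}$.

**Step 1: the size of $X$.** Inserting $1=\mathbb E_j+\partial_j$ on both sides of the $j$th summand gives
$$X=\alpha+\alpha^*+k^{-1/2}\sum_j\partial_j(U_j-\mathbb EU_j)\partial_j .$$
The last term preserves degree, and by (2) its norm on $\mathcal H_d$ is at most $2d/\sqrt k\le2$. Also by (2), $\|\alpha\Phi\|\le\sqrt d\|\Phi\|$ on $\mathcal H_d$.

The contractions $\mathbb E_jU_j\partial_j$ commute with one another, and with one another's adjoints, for distinct $j$. Hence $\alpha\alpha^*-\alpha^*\alpha\le1$, and
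$$\|\alpha^*\Phi\|\le\|\alpha\Phi\|+\|\Phi\|.\tag{4}$$
Consequently
$$\|X\Phi\|\le2\|\alpha\Phi\|+3\|\Phi\|\le5\sqrt d\,\|\Phi\|\qquad(\Phi\in\mathcal H_d).\tag{5}$$

**Step 2: $\Pi P_1$ nearly factors through $\alpha^{*2}$.** The operator $R=(1+\alpha^{*2}\alpha^2)^{-1}$ preserves degree, and $\|R\|,\|\alpha^2R\|\le1$. For a unit vector $\Phi\in\mathcal H_d$, put $x=\|\alpha R\Phi\|$. By (4),
$$x^2\le\|\alpha^*\alpha R\Phi\|\le1+x,$$
so $x\le2$. Now (3) and (5) give $\|P_1R\Pi\|\le7\rho$. Since $1-R=\alpha^{*2}\alpha^2R$, we obtain
$$\Pi P_1=\alpha^{*2}\Theta+R\Pi P_1,\qquad\|R\Pi P_1\|\le7\rho,\tag{6}$$
where $\Theta=\alpha^2R\Pi P_1$ has norm at most 2 and range in $\mathcal H_{d-2}$.

**Step 3: error against signal.** Put $\gamma^2=2\eta^{-1}(\operatorname{En}(S)/b^3)^{1/2}$. We claim that
$$\|Q_0\alpha^{*2}\Phi\|\le\gamma d\|\Phi\|\qquad(\Phi\in\mathcal H_{d-2}).\tag{7}$$
For $i\ne j$, the operator $U_iU_j$ is an average of four frequency shifts by $\pm\xi_i\pm\xi_j$, each multiplied by a scalar of modulus $|\omega_i\omega_j|\in\{0,1\}$. Since $\|y\|_2\le\sqrt b$, Cauchy–Schwarz gives, for every $\zeta$ and every choice of signs,
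$$\mathbb E\big[|\omega_i\omega_j|\,\psi(y(\zeta\pm\xi_i\pm\xi_j))^2\big]\le b^{-2}\operatorname{En}(S)^{1/2}\|\psi(y)^2\|_2\le\gamma^2 .$$
Therefore $\|Q_0U_iU_j\mathbb E_i\mathbb E_j\|\le\gamma$. Moreover,
$$\alpha^{*2}=k^{-1}\sum_{i\ne j}\partial_i\partial_jU_iU_j\mathbb E_i\mathbb E_j,$$
and $Q_0$ commutes with all the averaging projections. For $\Phi'\in\mathcal H_d$, (2) now gives
$$|\langle Q_0\alpha^{*2}\Phi,\Phi'\rangle|\le\frac\gamma k\|\Phi\|\sum_{i\ne j}\|\partial_i\partial_j\Phi'\|\le\gamma d\|\Phi\|\|\Phi'\|.$$
This proves (7).

**Step 4: error against error.** We claim that
$$|\langle\alpha^*\Phi,\beta^*\Phi'\rangle|\le dK^{-1/2}\|\Phi\|\|\Phi'\|\qquad(\Phi,\Phi'\in\mathcal H_d).\tag{8}$$
The inner product equals
$$(kk')^{-1/2}\sum_{i,j}\langle U_j\mathbb E_j\partial'_i\Phi,\ V_i\mathbb E'_i\partial_j\Phi'\rangle .$$
Fix $i,j$ and condition on all samples except $\sigma=(\omega_j,\xi_j)$ and $\tau=(\omega'_i,t_i)$. Then $\mathbb E_j\partial_i'\Phi=\varphi(\tau)$ depends only on $\tau$, and $\mathbb E_i'\partial_j\Phi'=\varphi'(\sigma)$ depends only on $\sigma$.

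Write $M_\xi$ for modulation and $T_tf=f(\cdot-t)$ for translation. The operator $U_j$ is an average of two scalar multiples of $M_{\pm\xi_j}$, and $V_i$ is an average of two scalar multiples of $T_{\pm t_i}$. Also
$$\langle M_\xi\varphi(\tau),T_t\varphi'(\sigma)\rangle=\chi(t,\xi)\langle T_{-t}\varphi(\tau),M_{-\xi}\varphi'(\sigma)\rangle .$$
So the conditional expectation is an average of four expressions of the form
$$\mathbb E\,\chi(t_i,\xi_j)^{\pm1}\langle z(\tau),z'(\sigma)\rangle,$$
where $\|z\|_2\le\|\varphi\|_2$, $\|z'\|_2\le\|\varphi'\|_2$, and $z,z'$ vanish on null samples.

By Cauchy–Schwarz, the vectors $z_t=\mathbb E[z1_{t_i=t}]$ satisfy $\sum_t\|z_t\|_2^2\le a^{-1}\mathbb E\|z\|_2^2$. The same holds for $z'$ with $b^{-1}$. The matrix $(\chi(t,\xi))$ has norm $\sqrt N$. Hence each expression has modulus at most $K^{-1/2}(\mathbb E\|\varphi\|_2^2\,\mathbb E\|\varphi'\|_2^2)^{1/2}$.

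After removing the conditioning, the $(i,j)$ term is at most $K^{-1/2}\|\partial'_i\Phi\|\|\partial_j\Phi'\|$ in modulus. Summing and using (2) proves (8).

**Step 5: combining the bounds.** For large $C_2$,
$$\|P_1\Pi Q_0\|,\ \|P_0\Pi Q_1\|,\ \|P_1\Pi Q_1\|\le\eta/100.\tag{9}$$
Indeed, if $k\ge\eta^{-C_2}Kd$, then $\|P_1\Pi\|\le5\rho\sqrt d$ controls the first and third norms. Otherwise (6) and (7) bound the first by $2\gamma d+14\rho$, which is small by the hypotheses. The mirror argument controls the second norm, and also the third if $k'\ge\eta^{-C_2}Kd$. In the remaining case $K\ge(d/\eta)^{C_2}$, and (4), (6), (8) bound the third norm by $C(\rho+\rho'+d^2K^{-1/2})$.

**Step 6: the degree grows slowly.** Let $\Phi\in\mathcal H_n$ be a unit vector, with $n+r\le d$. We have
$$P=1-\frac12\int_{-1}^1e^{i\theta g/\eta}e^{i\theta\rho X}\,d\theta,$$
where $\rho\le1$ and $X$ raises the degree by at most one. Taylor's theorem and (5) give
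$$\operatorname{dist}(P\Phi,\mathcal H_{n+r})\le\frac{\|X^r\Phi\|}{r!}\le\Big(\frac{5e\sqrt d}r\Big)^r\le2^{-r}$$
for large $C_1$. The same holds for $Q$, $P_1$ and $Q_1$.

Now $\Delta=P_1Q_0+P_0Q_1+P_1Q_1$. If $n+2r\le d$ and $\Delta'\in\{\Delta,\Delta^*\}$, the last estimate and (9) yield
$$\|\Delta'\Phi\|\le\eta/4,\qquad\operatorname{dist}(\Delta'\Phi,\mathcal H_{n+2r})\le4\cdot2^{-r}.$$
Taking $\Phi=\varphi\in\mathcal H_0$ gives the first conclusion. For the second, apply these bounds $2q$ times, projecting onto $\mathcal H_{2ri}$ after the $i$th application. Since $\|\Delta\|\le8$,
$$\|(\Delta^*\Delta)^q\varphi\|\le(\eta/4)^{2q}+2q\cdot8^{2q}\cdot4\cdot2^{-r}\le(\eta/2)^{2q}$$
for large $C_1$. ∎

## 4. Proof of Theorem D

We say that an object can be **guessed at cost $H$** if a random procedure, which knows the parameters but not the input, produces a suitable object with probability at least $e^{-H}$ for every input. Later guesses may use earlier ones, and their costs add. A choice among $n$ alternatives costs $\log n$.

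For a set $W$, let $P_W$ be multiplication by $1_W$ and let $Q_W$ be the Fourier multiplier $1_W$.

**Proposition 3.** Let $u$ be $a$-flat, let $\hat v$ be $b$-flat, and suppose $|\langle u,v\rangle|\ge\delta$, where $0<\delta\le1/2$. Put $K=ab/N$. At cost $\delta^{-C}K\Lambda$ one can guess a set $W$ with
$$|W|\le\delta^{-C}a,\qquad|W\cap\operatorname{supp}u|\ge\delta^Ca .$$

*Proof.* Note that $\delta\le\|u\|_1\|v\|_\infty\le\sqrt K$. We will twice use the following fact.

**(T)** If $w$ is $a$-flat, $\|\varphi\|_2\le5$ and $|\langle\varphi,w\rangle|\ge\theta$, then $W=\{|\varphi|\ge\theta/(2\sqrt a)\}$ satisfies $|W|\le100a/\theta^2$ and $|W\cap\operatorname{supp}w|\ge\theta^2a/100$.

The first bound is Chebyshev's inequality. The second follows from $\theta/2\le|\langle\varphi,w1_W\rangle|\le5\|w1_W\|_2$.

**Step 1: splitting.** Let $\kappa_0=(\delta^{-1}\log N)^{C_3}$, with $C_3$ large, and let $\kappa=\min(\kappa_0,(8/\delta)^4K)$. At cost $C\kappa\Lambda\le\delta^{-C}K\Lambda$, guess the containers $A'$ and $S'$ that Lemma 1 provides for the supports of $u$ and $\hat v$.

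Split $u$ into a *structured* piece $P_{A'}u$ and an *unstructured* remainder. Split $v$ likewise, using $Q_{S'}$. Some pair of pieces $u_1,v_1$ has $|\langle u_1,v_1\rangle|\ge\delta/4$. Guess which of the four pairs it is.

If $v_1$ is unstructured, then $\|v_1\|_4^4\le b/(N\kappa)$, so
$$\delta/4\le\|u_1\|_{4/3}\|v_1\|_4\le(K/\kappa)^{1/4}.$$
By symmetry, the same bound on $K/\kappa$ holds if $u_1$ is unstructured. Therefore
$$\text{if either piece is unstructured, then }\kappa=\kappa_0\text{ and }K\ge(\delta/4)^4\kappa_0.\tag{10}$$

In Steps 2–4, assume that either $v_1$ is structured or both pieces are unstructured. We prove the following stronger statement.

**(∗)** At cost $\delta^{-C}K\Lambda$ one can guess a set of size at most $\delta^{-C}a$ that contains at least $\delta^Ca$ points $t\in\operatorname{supp}u_1$ with $|v_1(t)|\ge\delta/(16\sqrt a)$.

If $v_1$ is structured, put $S^*=S'\cup(-S')$ and $L=\min(2L(\kappa),N)$. Otherwise put $S^*=G$ and $L=N$. In both cases $|S^*|\le Lb$. Set $\eta=2^{-20}\delta^3$ and $q=\lceil\log L\rceil$.

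**Step 2: a target vector.** After multiplying $v_1$ by $1$ or $i$, we have $|\langle u_1,\operatorname{Re}v_1\rangle|\ge\delta/8$. Let $g=\sqrt a\operatorname{Re}v_1$, and let $u_2$ be the restriction of $u_1$ to $\{|g|\ge\delta/16\}$. Then $|\langle u_2,\operatorname{Re}v_1\rangle|\ge\delta/16$.

The function $x=|\widehat{\operatorname{Re}v_1}|$ is supported in $S^*$, with $\|x\|_1\le\sqrt b$ and $\|x\|_2\le1$. After multiplying $u_2$ by $1$ or $i$, we have $\sum x\,|\operatorname{Re}\hat u_2|\ge\delta/32$. Put $y=\sqrt b\operatorname{Re}\hat u_2$. Frequencies with $|y|<\delta/64$ contribute at most $\delta/64$ to this sum, so
$$\sum_{\xi\in S^*,\ |y(\xi)|\ge\delta/64}|\hat u_2(\xi)|^2\ge2^{-12}\delta^2 .$$

Use the notation of Section 3 for the pair $u_2,v_1$, so that $A=\operatorname{supp}u_2$. Since $\psi(y)\ge1/2$ where $|y|\ge\delta/64$, we get $\langle Q_0Q_{S^*}u_2,u_2\rangle\ge2^{-13}\delta^2$. Also $\|(1-P_0)u_2\|_2\le16\eta/\delta$. Thus $\varphi_0=P_0Q_0Q_{S^*}u_2$ satisfies
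$$\|\varphi_0\|_2\le4,\qquad|\langle\varphi_0,u_2\rangle|\ge3\cdot2^{-15}\delta^2.\tag{11}$$

**Step 3: estimating the target.** Let $d$ be as in Proposition 2. Then $d\le Cq^2/\eta\le C(\log N)^2/\eta$, with constants independent of $C_3$. Take $\lceil\eta^{-C_2}Kd^2\rceil$ samples of a structured piece and $\lceil\eta^{-C_2}K\rceil$ samples of an unstructured piece. Here $u_2$ has the same type as $u_1$. By $K\ge\delta^2$ and (10), the hypotheses of Proposition 2 hold if $C_3$ is large.

For a matrix $T$, let $\mathcal S(T)$ be obtained by replacing each singular value $\sigma$ with $(\sigma-\eta)_+$. Then $T-\mathcal S(T)$ is the Hilbert–Schmidt projection of $T$ onto the convex set of matrices of operator norm at most $\eta$. Hence $\mathcal S$ is 1-Lipschitz in the Hilbert–Schmidt norm, and
$$\|\mathcal S(PQ)-\mathcal S(\Delta)\|_{HS}^2\le\|P_0Q_0\|_{HS}^2=\frac{\|\psi(g)\|_2^2\|\psi(y)\|_2^2}N\le\eta^{-4}K .$$
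Since $(\sigma-\eta)_+\le(\sigma/\eta)^{2q}$, Proposition 2 gives $\mathbb E\|\mathcal S(\Delta)z\|_2^2\le16^{-q}\|z\|_2^2$ for every fixed $z$. Apply this to the columns of $Q_{S^*}P_A$, whose squared norms sum to $|S^*||A|/N\le LK$. We obtain
$$\mathbb E\|\mathcal S(PQ)Q_{S^*}P_A\|_{HS}^2\le2\eta^{-4}K+2\cdot16^{-q}LK\le4\eta^{-4}K.\tag{12}$$

Let $\tilde u$ be the average of $2\sqrt a\,\omega1_{\{t\}}$ over $k''=\lceil16\eta^{-6}K\rceil$ further independent samples of $u_2$, and put
$$\varphi=\mathcal S(PQ)Q_{S^*}\tilde u .$$
This vector is determined by the samples, $S^*$ and the parameters. By independence and (12),
$$\mathbb E\|\mathcal S(PQ)Q_{S^*}(\tilde u-u_2)\|_2^2\le\frac4{k''}\,\mathbb E\|\mathcal S(PQ)Q_{S^*}P_A\|_{HS}^2\le\eta^2 .$$
Also $\|\mathcal S(PQ)-PQ\|\le\eta$ and $\mathbb E\|\Delta Q_{S^*}u_2\|_2^2\le\eta^2$. Therefore $\mathbb E\|\varphi-\varphi_0\|_2^2\le9\eta^2$, and $\|\varphi-\varphi_0\|_2\le5\eta$ with probability at least $1/2$.

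On this event, (11) gives $\|\varphi\|_2\le5$ and $|\langle\varphi,u_2\rangle|\ge2^{-14}\delta^2$. Then (T) produces the set in (∗).

**Step 4: the cost of the samples.** The laws of the samples depend on the input, so we replace them with known laws. If one sample has law $\pi\le D\pi_0$, drawing it from $\pi_0$ reduces the success probability by a factor of at most $D$.

For unstructured pieces and for the last $k''$ samples, take $\pi_0$ uniform on all $4N+1$ values. The total cost is $\delta^{-C}K\log N$.

For a structured piece, let $\pi_0$ put mass $1/2$ on the null sample and spread the rest uniformly over the non-null samples located in its container. Then $D=8L(\kappa)$ is admissible. Under our assumption, if any piece is structured then $v_1$ is, so $q\le C\log^8(2\kappa_0)$. These samples therefore cost at most
$$\delta^{-C}Kd^2\log(8L(\kappa))\le\delta^{-C}K\log^C(2\kappa_0)\le\delta^{-C}K\log N .$$
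This proves (∗).

**Step 5: the remaining case.** Suppose $u_1$ is structured and $v_1$ is not. Apply (∗) with time and frequency exchanged. It gives a set $W'$ of size at most $\delta^{-C}b$ that contains $\delta^Cb$ frequencies where $|\hat u_1|\ge\delta/(16\sqrt b)$. Hence $\langle Q_{W'}u_1,u_1\rangle\ge\theta$, where $\theta=\delta^C$.

Let $\tilde u$ be the empirical average formed from $k$ samples of $u_1$. Then
$$\mathbb E\|Q_{W'}(\tilde u-u_1)\|_2^2\le\frac{4a|W'|}{kN}\le\frac{\theta^2}8$$
for some $k\le\delta^{-C}K$. With probability at least $1/2$, (T) applies to $\varphi=Q_{W'}\tilde u$ and $u_1$, with $\theta/2$ in place of $\theta$. Guessing these samples costs $\delta^{-C}K\log N$. ∎

*Proof of Theorem D.* We first treat the weaker norm
$$[h]_b=\sup\{|\langle h,v\rangle|:\hat v\text{ is }b\text{-flat}\}.$$
We claim that $Y_a$ can be partitioned into at most $\exp(\delta^{-C_4}K\Lambda)$ sets of diameter at most $4\delta$ in this norm, where $K=ab/N$ and $C_4$ is absolute. Since $[h]_b\le\sqrt K$ on $Y_a$, we may assume $K\ge\delta^2$.

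Given $h\in Y_a$, let $A=\{|h|\ge(\delta/4)^2a^{-1/2}\}$. Then $|A|\le a':=16a/\delta^2$ and $\|h1_{A^c}\|_2\le\delta/4$.

Start with $A^*=\emptyset$. While $[h1_{A\setminus A^*}]_b>\delta/4$, apply Proposition 3 to the $a'$-flat vector $(\delta/4)h1_{A\setminus A^*}$, with correlation $\delta^2/16$, and add the resulting set to $A^*$. Each round covers $\delta^Ca'$ new points of $A$, so there are at most $\delta^{-C}$ rounds. We also guess their number. At total cost $\delta^{-C}K\Lambda$ we obtain $A^*$ with
$$|A^*|\le\delta^{-C}a,\qquad[h-h']_b\le\delta/2,\quad\text{where }h'=h1_{A^*}.$$

Next start with $z=0$, and put $\tau=\delta\sqrt N/(4\sqrt b)$. While $\|\widehat{h'-z}\|_\infty>\delta/(2\sqrt b)$, some function $e=\omega\chi(\cdot,\xi)1_{A^*}$, with $\omega\in\{\pm1,\pm i\}$, has $\operatorname{Re}\langle h'-z,e\rangle\ge\tau$. Replacing $z$ by $z+\tau e/|A^*|$ decreases $\|h'-z\|_2^2$ by at least $\tau^2/|A^*|\ge\delta^C/K$. There are thus at most $\delta^{-C}K$ steps. Each costs $\log(4N+1)$, including the option of stopping. At the end, $[h-z]_b\le\delta$.

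We have constructed one random vector $z$ with $\mathbb P([h-z]_b\le\delta)\ge e^{-H}$ for every $h\in Y_a$, where $H=\delta^{-C_4}K\Lambda$. A subset of $Y_a$ with mutual distances greater than $2\delta$ therefore has at most $e^H$ elements. A maximal such subset gives the claimed partition.

Finally, grouping the decreasing rearrangement of $|\hat h|$ into dyadic blocks gives
$$\|\hat h\|_{(b)}^2\le\sum_{1\le2^j\le b}[h]_{2^j}^2 .$$
Apply the claim with $2^j$ in place of $b$ and $\delta_j=c\delta(2^j/b)^{1/(2C_4)}$ in place of $\delta$. For small $c$, the common refinement of these partitions has cells of diameter at most $\delta$ in the required norm. The logarithm of the number of cells is at most
$$\sum_j\delta_j^{-C_4}\frac{a2^j}N\Lambda\le\delta^{-C_0}K\Lambda.$$
Choose one point from each cell. ∎

## 5. Describing all level sets at once

Fix $1\le s\le N$ and $0<\varepsilon\le1/2$. Put
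$$\mathcal F=\{f:\|f\|_2=1,\ \|\hat f\|_1\le\sqrt s\},\qquad\lambda_j=2^{-j}\sqrt{s/N}.$$
Every $f\in\mathcal F$ has $\|f\|_\infty\le\lambda_0$. Indices run over $0\le j\le j_*$, where $j_*$ is least with $N\lambda_{j_*}^2\le\varepsilon$.

**Proposition 4.** There are functions $\ell_j$ from subsets of $G$ to $[0,\infty]$, with $\sum_We^{-\ell_j(W)}\le1$, such that every $f\in\mathcal F$ has sets $W_j$ satisfying
$$\sum_j\lambda_j^2|W_j|\le100,\qquad\sum_j\lambda_j^2\,\big|\{|f|>\lambda_j/2\}\setminus W_j\big|\le\varepsilon,\qquad\sum_j4^{-j}\ell_j(W_j)\le\varepsilon^{-C}\Lambda .$$

*Proof.* Let $\Gamma(H)$ be obtained from $H\in\mathbb C^G$ by applying the 1-Lipschitz map $z\mapsto z(1-s^{-1/2}/|z|)_+$ to each Fourier coefficient. The function
$$\Psi(H)=\operatorname{Re}\langle f,H\rangle-\tfrac12\|\Gamma(H)\|_2^2$$
has gradient $f-\Gamma(H)$. Since $\operatorname{Re}\langle f,H\rangle\le1+\|\Gamma(H)\|_2$, we have $\Psi\le3/2$.

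Put $B=48/\varepsilon$ and $H_{-1}=0$. Successively choose $h_j$ to maximize
$$\Psi(H_{j-1}+h)-\lambda_j\|h\|_1/16\quad\text{over }\|h\|_\infty\le B\lambda_j,$$
and set $H_j=H_{j-1}+h_j$ and $f_j=\Gamma(H_j)$. Comparison with $h=0$ and telescoping give $\sum\lambda_j\|h_j\|_1\le24$. By optimality, $|f(t)-f_j(t)|>\lambda_j/16$ forces $|h_j(t)|=B\lambda_j$. Hence
$$\sum_j\lambda_j^2\,|\{|f-f_j|>\lambda_j/16\}|\le24/B=\varepsilon/2.\tag{13}$$

Let $a_j=\max(1,\lceil\|h_j\|_1/(B\lambda_j)\rceil)\le N$ and $w_j=B^2\lambda_j^2a_j$. Then
$$h_j\in\sqrt{w_j}\,Y_{a_j},\qquad\sum w_j\le24B+\tfrac43B^2\le2B^2 .$$
Any vectors $z_j\in\sqrt{w_j}\,Y_{a_j}$ satisfy
$$\Big\|\sum_jz_j\Big\|_2^2\le2\sum_{j\le j'}\|z_j\|_1\|z_{j'}\|_\infty\le4\sum_jw_j\le8B^2 .$$
So $\Gamma(\sum z_j)$ has at most $8B^2s$ nonzero Fourier coefficients.

We now quantize each $h_j$, with increasing accuracy at later levels. Put $b=\lceil16B^2s\rceil$ and $\delta_n=c\varepsilon^22^{-n/C_0}$. Fix the nets of Theorem D in advance. For $j\le i$, choose $h_{j,i}$ in $\sqrt{w_j}$ times the $\delta_{i-j}$-net of $Y_{a_j}$, with
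$$\|\hat h_j-\hat h_{j,i}\|_{(b)}\le\delta_{i-j}\sqrt{w_j}.$$
Let $\tilde f_i=\Gamma(\sum_{j\le i}h_{j,i})$. The difference $f_i-\tilde f_i$ has at most $b$ nonzero Fourier coefficients, so
$$\|f_i-\tilde f_i\|_2\le\sum_{j\le i}\delta_{i-j}\sqrt{w_j}.$$
By Young's inequality, $\sum_i\|f_i-\tilde f_i\|_2^2\le2B^2(\sum\delta_n)^2\le\varepsilon/512$ for small $c$. Together with (13) and Chebyshev's inequality, this gives
$$\sum_i\lambda_i^2\,|\{|f-\tilde f_i|>\lambda_i/8\}|\le\varepsilon .$$

Set $W_i=\{|\tilde f_i|>\lambda_i/4\}$. The second assertion follows. So does the first, because $\sum_i\lambda_i^2|\{|f|>\lambda_i/8\}|\le\frac43\cdot64$.

Let $e^{-\ell_i(W)}$ be the probability of obtaining $W_i=W$ when $a_0,\dots,a_i$ are chosen uniformly in $\{1,\dots,N\}$ and the net points are then chosen uniformly. This does not depend on $f$. Since $a_jb/N\le17\cdot4^jw_j$,
$$\ell_i(W_i)\le(i+1)\log N+17\Lambda\sum_{j\le i}\delta_{i-j}^{-C_0}4^jw_j .$$
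Therefore
$$\sum_i4^{-i}\ell_i(W_i)\le2\log N+34B^2\Lambda\sum_{n\ge0}4^{-n}\delta_n^{-C_0}\le\varepsilon^{-C}\Lambda.\qquad∎$$

## 6. Proof of Theorem B

As in [4], we run one entropic descent through all amplitude levels, on the symmetric difference of two samples. Here the corrections at level $j$ are confined to $W_j$. This makes their locations cheap to record and removes the factor $\log s$.

First consider independent sampling. Put $p=m/N$ and $\mu=m/s$, so that $\lambda_j^2=4^{-j}p/\mu$. Let $\beta=c\varepsilon^2$ with $c$ small. We assume $\mu\ge\varepsilon^{-C}\Lambda$ with $C$ sufficiently large.

**Symmetrization.** Define
$$\phi_j(z)=\min(|z|,\lambda_j)^2-\min(|z|,\lambda_j/2)^2 .$$
This function takes values in $[0,\lambda_j^2]$, is $2\lambda_j$-Lipschitz, and vanishes for $|z|\le\lambda_j/2$. For each $f\in\mathcal F$ fix sets $W_j$ from Proposition 4, and put $F_f=\sum_j\phi_j(f)1_{W_j}$. By telescoping,
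$$0\le F_f\le|f|^2,\qquad\sum_tF_f(t)\ge1-2\varepsilon .$$

Let $\Omega'$ be an independent copy of $\Omega$. For fixed $f$, the sum $\sum_{\Omega'}F_f$ has variance at most $p^2/\mu$. It is therefore at least $(1-3\varepsilon)p$ with probability at least $1/2$. Put $U=\Omega\triangle\Omega'$ and $\sigma_t=1_{\Omega'}(t)-1_\Omega(t)$. Conditioning on $\Omega$ gives
$$\mathbb P\Big(\exists f\in\mathcal F:\sum_\Omega|f|^2<(1-5\varepsilon)p\Big)\le2\,\mathbb P\Big(\exists f\in\mathcal F:\sum_{t\in U}\sigma_tF_f(t)>2\varepsilon p\Big).\tag{14}$$
Given $U$, the $\sigma_t$ with $t\in U$ are independent uniform signs.

**Sample counts.** We have $\mathbb Ee^{|U\cap W|}\le e^{4p|W|}$. By a union bound, with probability at least $1-e^{-\beta\mu}$,
$$|U\cap W|\le4p|W|+\ell_j(W)+\beta\mu+j+1\qquad\text{for all }j,W.$$
Fix such a $U$. For every $f\in\mathcal F$, the numbers $n_j=|U\cap W_j|$ then satisfy
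$$\sum_j4^{-j}n_j\le500\mu.\tag{15}$$

**Descent.** Let $\mathcal D$ consist of the $4N$ functions $\omega\chi(\cdot,\xi)$ with $\omega\in\{\pm1,\pm i\}$. For a probability measure $\nu$ on $\mathcal D$, write $f_\nu=2\lambda_0\mathbb E_{z\sim\nu}z$. Every $f\in\mathcal F$ equals $f_\pi$ for some $\pi$.

Put $\gamma=\varepsilon/1000$ and $\tau_j=\gamma2^{-j}/4$. Start with $\nu$ uniform, and process the stages $j=0,\dots,j_*$ in order without resetting $\nu$.

At stage $j$, suppose some $t\in U\cap W_j$ has $|f(t)-f_\nu(t)|>\gamma\lambda_j$. For some $\omega\in\{\pm1,\pm i\}$, the function $\zeta(z)=\operatorname{Re}(\omega z(t))\in[-1,1]$ then satisfies $\mathbb E_\pi\zeta-\mathbb E_\nu\zeta\ge\tau_j$. Replace $\nu$ by the probability measure proportional to $e^{\tau_j\zeta}\nu$. By Hoeffding's lemma, the relative entropy $D(\pi\|\nu)$ decreases by
$$\tau_j\mathbb E_\pi\zeta-\log\mathbb E_\nu e^{\tau_j\zeta}\ge\tau_j^2/2 .$$
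Repeat until no such $t$ remains, and let $g_j$ be the resulting function $f_\nu$. Initially $D(\pi\|\nu)\le\log(4N)$, so the numbers $T_j$ of updates satisfy
$$\sum_j4^{-j}T_j\le32\gamma^{-2}\log(4N).\tag{16}$$
By (15),
$$\sum_j\sum_{t\in U\cap W_j}|\phi_j(f(t))-\phi_j(g_j(t))|\le2\gamma\sum_j\lambda_j^2n_j\le\varepsilon p.\tag{17}$$

**Union bound.** The updates commute. So $g_j$ is determined by a *$j$-record*, which lists for each $i\le j$ the set $W_i$ and a multiset of $T_i$ pairs $(t,\omega)$ with $t\in U\cap W_i$. Give this record the length
$$M_j=\sum_{i\le j}\big(\ell_i(W_i)+8\beta n_i+T_i\log(1/\beta)\big).$$
The sum of $\beta^{|\mathcal M|}$ over all multisets $\mathcal M$ on $4n$ symbols is $(1-\beta)^{-4n}\le e^{8\beta n}$. Hence the sum of $e^{-M_j}$ over all $j$-records is at most 1.

By Hoeffding's inequality, with probability at least $1-e^{-\beta\mu}$ over the signs, every $j$ and every $j$-record satisfy
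$$\sum_{t\in U\cap W_j}\sigma_t\phi_j(g_j(t))\le\lambda_j^2\sqrt{2n_j(M_j+\beta\mu+j+1)}.\tag{18}$$
For the records of any $f\in\mathcal F$, Proposition 4, (15) and (16) give
$$\sum_j4^{-j}(M_j+\beta\mu+j+1)\le\varepsilon^{-C}\Lambda+6000\beta\mu\le\varepsilon^2\mu/1000,$$
by our choice of $\beta$ and the lower bound on $\mu$. By Cauchy–Schwarz and (15), the right sides of (18) sum to at most $\varepsilon p$. With (17), this gives $\sum_U\sigma_tF_f(t)\le2\varepsilon p$ for all $f\in\mathcal F$. The left side of (14) is therefore at most $4e^{-\beta\mu}$.

**Samples of fixed size.** An independent sample of mean size $(1-\varepsilon)m$ has at most $m$ elements with probability at least $1-e^{-c\varepsilon^2m}$. It can be coupled with a uniform $m$-element set that contains it on this event. The lower bound passes to the larger set, with constant $1-6\varepsilon$. Replacing $\varepsilon$ by $\varepsilon/6$ and enlarging $C$ proves Theorem B in both models. ∎

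## 7. Recovery and optimality

*Proof of Theorem A(a).* Apply Theorem B with $\varepsilon=1/2$ and $16s$ in place of $s$. Taking $f=\hat z$, we see that every $z$ satisfies
$$\|z\|_2\le2\|\mathsf F_\Omega z\|_2+\frac{\|z\|_1}{4\sqrt s}.$$
Indeed, Theorem B applies when $\|z\|_1\le4\sqrt s\|z\|_2$, and the inequality is trivial otherwise.

Take $z=x^\sharp-x$, so that $\|\mathsf F_\Omega z\|_2\le2\nu$. Splitting $\|x^\sharp\|_1\le\|x\|_1$ over the support of $x_s$ and its complement gives $\|z\|_1\le2\sqrt s\|z\|_2+2\|x-x_s\|_1$. Substituting and rearranging proves the bound. ∎

*Proof of Theorem A(b).* If $\ell_1$ minimization with a real $m'\times N$ matrix recovers all $2k$-sparse vectors, then $m'\ge ck\log(N/4k)$ [10, Theorem 10.11]. Separating real and imaginary parts, so that $m'=2m$, settles the case $2\le s\le\sqrt N$ for large $N$. Recovery also fails if $m<s$. We may therefore assume $\sqrt N\le m\le N/2$.

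Couple $\Omega$ with an independent sample of density $p'=3m/(2N)\le3/4$ that contains it with probability $1-o(1)$. Put $g=\lfloor(\log m)/(8p')\rfloor$. An interval of length $2g$ misses this sample with probability at least $e^{-4p'g}\ge m^{-1/2}$. There are at least $cm/\log m$ disjoint such intervals, so one of them misses $\Omega$ with probability $1-o(1)$.

Let $\hat z$ be a translate of $(1-|\xi|/g)_+$ supported in that interval. Then $\mathsf F_\Omega z=0$. The Fejér kernel formula gives
$$\|z\|_1=\sqrt N,\qquad|z(t)|\le\frac{N^{3/2}}{4gt^2}\quad(0<|t|\le N/2).$$
So more than half of $\|z\|_1$ lies on a set $T$ with $|T|\le2N/g+3\le Cm/\log N\le s$, provided $c$ is small. The vectors $z1_T$ and $-z1_{T^c}$ have the same measurements, and the second has smaller $\ell_1$ norm. Thus $z1_T$ is not recovered. ∎

*Proof of Corollary C.* Apply Theorem B with $\varepsilon=1/2$ and $s=m/(C\log N)$. Every $f$ vanishing on $\Omega$ then has $\|\hat f\|_1\ge\sqrt s\|f\|_2$. For $F(\theta)=\sum_{n\in I}c_ne^{2\pi in\theta}$, take $f(n)=c_ne^{2\pi in\theta}$. This gives
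$$\frac1N\sum_{\xi\in\mathbb Z_N}|F(\theta-\xi/N)|\ge\sqrt{s/N}\,\|F\|_{L^2(\mathbb T)}.$$
Integrate over $\theta$. ∎
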